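# Embedded minimal surfaces in positive Ricci curvature have area sublinear in the genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a closed three-manifold of positive Ricci curvature, a closed embedded minimal surface of large genus $g$ has area at most $Cg\exp(-c(\log g)^{1/4})$. Thus the linear bound of Choi and Wang is never of the right order, which answers a question of Matthiesen and Siffert. Their theorem that the homology systoles tend to zero follows, with a rate and for linearly many independent loops.

## 1. Introduction

Let $M$ be a closed Riemannian three-manifold with $\operatorname{Ric}\ge\kappa>0$, and let $\Sigma\subset M$ be a closed embedded minimal surface.

**Previous results.** In the orientable case, the eigenvalue estimate of Choi and Wang [CW] and the Yang–Yau inequality [YY] give
$$\operatorname{Area}(\Sigma)\le 16\pi(g+1)/\kappa .$$
This bound underlies the compactness theorem of Choi and Schoen [CS]. To my knowledge its order of growth has not been improved; see [MS], and [Ca] for a recent account. Better lower bounds for $\lambda_1$, including Yau's conjectured value $2$ in $S^3$, only change the constant in this argument.

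Matthiesen and Siffert [MS] proved that, for fixed $k$, the $k$-th homology systole tends to zero as $g\to\infty$. Their proof gives no rate. They asked whether the linear area bound is sharp, and in particular whether $\operatorname{Area}=o(g)$ in $S^3$.

**New results.** Below, $c,C>0$ depend only on $M$. The surface may be non-orientable or one-sided, and $A$ is its second fundamental form.

**Theorem A.** If $\mathcal A=\operatorname{Area}(\Sigma)\ge C$, then
$$\frac1{\mathcal A}\int_\Sigma(1+|A|^2)\ \ge\ c\exp\big(c(\log\mathcal A)^{1/4}\big).$$

**Theorem B.** With $b=2+\dim H_1(\Sigma;\mathbb Z/2)$,
$$\operatorname{Area}(\Sigma)\le C\,b\,\exp\big(-c(\log b)^{1/4}\big).$$
The same bound holds with $b=2+\operatorname{Index}(\Sigma)$.

**Corollary C.**

1. Let $0<\lambda<1$. If $\Sigma$ is orientable of genus $g\ge2$, it contains $\lfloor\lambda g\rfloor$ homologically independent loops of length at most $C_\lambda\exp(-c(\log g)^{1/4})$.
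2. For all large $g$, no metric maximizing $\lambda_1\cdot\operatorname{Area}$ in genus $g$ is induced by a minimal embedding in the round $S^3$.

Part 2 settles a second question raised in [MS]. I do not determine the optimal growth rate. As noted in [MS], no known family has area growing faster than $\sqrt g$, and the method here does not give a power saving.

**Idea of the proof.** If two nearly parallel sheets are at distance $w$, the Jacobi equation gives, to leading order,
$$-\Delta\log w=|\nabla\log w|^2+|A|^2+\operatorname{Ric}(\nu,\nu).$$
We sum a smoothed form of this identity over all pairs of sheets. A pair separated by $\theta$ sheets gets weight $\theta^{\gamma-1}$, with $\gamma$ small. The Ricci term then contributes at least a constant times $\mathcal A^{\gamma/2}/\gamma$ per unit area.

The errors come from places where the sheets are not nearly parallel. We control them by the positive terms at smaller scales, and averaging over those scales gains a factor $\gamma$. This makes absorption possible.

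The two-point variation goes back to Frankel [F]. Absorption by a small exponent is in the spirit of Lewis [Le]. Lemma 8 is modelled on Kiselman's minimum principle [K], and Lemma 9 on Nevanlinna's first main theorem for the Gauss map. The proof of Theorem A uses only first variation, the Codazzi equation, the monotonicity formula and the Besicovitch maximal theorem.

## 2. Set-up

Scale $M$ so that its injectivity radius exceeds $3$, and so that the distance $d$ from any point satisfies $|\nabla^2(d^2/2)-\mathrm{Id}|\le d^2/10$ for $d\le2$. Let $\mu$ be the area measure of $\Sigma$, and put
$$k=|A|,\qquad \mathcal E=\int(1+k^2)\,d\mu,\qquad k_*=1+(\mathcal M k^{3/2})^{2/3}.$$
Here $\mathcal M$ is the centred maximal operator of $\mu$ over balls of $M$. By Besicovitch's theorem, $\int k_*^2\,d\mu\lesssim\mathcal E$.

Implied constants depend only on $M$, and also on $\varepsilon$ where indicated. We write $d^*s=ds/s$ and $\dot f=s\partial_sf$.

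**Parameters.** For a small constant $c_0$, chosen at the end, set
$$L=c_0(\log\mathcal A)^{1/4},\qquad \delta=e^{-L},\qquad \gamma=\frac{L}{1000\log\mathcal A},\qquad \Lambda=\delta^{-1/100}=\mathcal A^{10\gamma},$$
$$r_0=\mathcal A^{-1/2},\qquad s_*=\mathcal A^{-1/4}.$$
We take $\mathcal A$ large, depending on $c_0$ and $\varepsilon$. Then
$$L\ge1,\qquad\gamma L^3\le c_0^4,\qquad \gamma^{-1}\le\Lambda,\qquad s_*\le\delta^{100}.\tag{1}$$

**Local notation.** Fix $x\in\Sigma$ and a scale $s>0$. For a function $f$ of $y\in\Sigma$, put
$$[f]=[f](x,s)=s^{-2}\int f\,d\mu(y).$$
Inside brackets we use the metric rescaled by $s^{-2}$, in which the second fundamental form has norm $\tilde k=sk$. Derivatives in $x$ use the original metric.

For $d=d(x,y)\le2$ we identify $T_xM$ with $T_yM$ by radial parallel transport. Let $z$ be the rescaled position vector of $y$ from $x$, so that $|z|=d/s$. Let $e$ and $\nu$ be unit normals at $x$ and $y$; their signs will not matter. Put
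$$\zeta=z\cdot\nu,\quad h=z\cdot e,\quad w=|\zeta|+|h|,\quad \xi=z-\zeta\nu,$$
$$a=\nu\cdot e,\quad u=\nu-ae,\quad q=|u|^2=1-a^2 .$$
If $a\ge0$, then $|\zeta-h|\le2|u||z|$.

Let $\varphi(d)$ be a cutoff equal to $1$ for $d\le1$ and to $0$ for $d\ge2$. Put
$$E=\varphi(d)e^{-|z|^2},\qquad \hat E=e^{-d^2/2s^2}.$$
The symbol $\tilde E$ denotes $(1+|z|)^CE$, with an absolute exponent that may change from line to line. Thus $\tilde E\lesssim\hat E$. Terms containing a derivative of $\varphi$ are $O(s^j\hat E)$ for every $j\ge2$, and we include them in the error terms without comment.

**The basic quantities.** Let $Q(\zeta)=\frac12(\zeta^6+3\zeta^4+6\zeta^2+6)$, so that $2\zeta Q-Q'=\zeta^7$. Define
$$\Theta=[\hat E],\quad \theta_0=[Q(\zeta)E],\quad D=[\zeta^8E],\quad J=s^{-2}[\zeta^6qE],\quad X=s^{-1}[\zeta^7E\nu]\in T_xM .$$
The tangential part of $X$ is $X^\top=s^{-1}[\zeta^7Eu]$. We have
$$|X^\top|^2\le DJ,\qquad [\zeta^6q\tilde E]\lesssim s^2J(2s).\tag{2}$$
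For a function of the scale, put $\langle f\rangle(r)=20\int_r^\infty(r/s)^{20}f(s)\,d^*s$. This average commutes with the dot derivative. Define
$$\theta(r)=(r/r_0)^{20}+\langle\theta_0\rangle(r),\qquad \beta(s)=20\int_0^s(r/s)^{20}\theta(r)^{\gamma-1}d^*r,\qquad \ell=\beta\,\theta^{1-\gamma}.$$
Roughly, $\theta(x,r)$ counts the sheets within distance $r$ of $x$. By Fubini,
$$\int_0^\infty\beta f\,d^*s=\int_0^\infty\theta^{\gamma-1}\langle f\rangle\,d^*r.\tag{3}$$
Finally, put
$$G(x)=\int_0^\infty\beta J\,d^*s,\qquad K=k_*+G^{1/2}.$$

**Where embeddedness is used.** Since $\Sigma$ is smooth and embedded, $|\zeta|\le C_\Sigma s|z|^2$ and $|u|\le C_\Sigma s|z|$. Moreover $\theta_0\to3\pi$ as $s\to0$. Hence $D$, $J$, $X$ and $\nabla X$ vanish like powers of $s$, uniformly in $x$. This justifies the integrations at $s=0$ below and shows that $G$ is bounded. The constant $C_\Sigma$ enters no estimate.

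**Lemma 1.**

(a) We have $\theta(s)\approx(s/r_0)^{20}+[(1+|z|)^{-22}]$. For $r\le s$,
$$1\lesssim\theta(r)\lesssim\theta(s)\le(s/r)^{20}\theta(r),\qquad \theta(x,s)\lesssim(1+|z|)^{22}\theta(y,s),\qquad \Theta+\langle\Theta\rangle\lesssim\theta .$$
Also $\theta(s)^\gamma\lesssim\Lambda$ for $s\le1$, and $1\lesssim\Theta(r)\lesssim\Theta(s)$ for $r\le s\le s_*$.

(b) We have $1\lesssim\ell\le\gamma^{-1}$ and $\beta(s)\le2^{20}\beta(2s)$.

(c) We have $\dot\Theta\le2\Theta+CD(2s)+C\mathcal As^{10}$ and $\int_0^1\theta^{\gamma-1}[\zeta^2\tilde E]\,d^*s\lesssim\Lambda^2$.

*Proof.* The first formula in (a) follows by integrating the Gaussian over scales. The region $d\ge1$ contributes $O(\mathcal As^{20})$, which is dominated by $(s/r_0)^{20}$. The rest of (a) follows from this formula, the definition of $\theta$ and the monotonicity formula. For (b), insert $(r/s)^{20}\theta(s)\le\theta(r)\lesssim\theta(s)$ in the definition of $\beta$.

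For (c), first variation with the field $\varphi\hat Ez$ gives
$$\big|\dot\Theta-[\zeta^2\varphi\hat E]\big|\le\tfrac15[d^2\varphi\hat E]+C\mathcal As^{10}.$$
Since $\zeta^2\le1+\zeta^8$, the first claim follows. Integration gives $\int_0^r[\zeta^2\tilde E]\,d^*s\lesssim\theta(r)$ for $r\le1$. So the scales with $2^{j-1}<\theta\le2^j$ contribute $O(2^{j\gamma})$ to the integral in (c). The sum over $j$ is $O(\Lambda/\gamma)$. ∎

For $s\ge s_*$ we have $\beta\le\Lambda(r_0/s)^{19}$, so
$$\int_{s_*}^\infty\beta\,\mathcal A\,(s^{-4}+s^4)\,d^*s\lesssim1.\tag{4}$$
Thus scales above $s_*$ contribute $O(1)$, for each $x$, to all the $\beta$-weighted integrals below.

## 3. First variation identities

Let $\mathcal Y(y,\nu)\in T_yM$ be smooth on the unit tangent bundle and even in $\nu$. Let $\nabla\mathcal Y$ be its derivative in $y$ with $\nu$ held parallel. Let $\operatorname{div}^\circ\mathcal Y$ be the trace of $\nabla\mathcal Y$ over $T_y\Sigma$, evaluated at the normal of $\Sigma$. With $A=\nabla\nu$ and an orthonormal tangent frame $f_j$, minimality gives
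$$[\operatorname{div}^\circ\mathcal Y]=-[A:\partial\mathcal Y],\qquad A:\partial\mathcal Y=\sum_j\partial_\nu\mathcal Y(Af_j)\cdot f_j.\tag{5}$$

Put $\omega=\dot\theta_0-D$. For $R=Q$ or $R=\zeta^8$, define $\omega_R\in T_x\Sigma$ by
$$\omega_R\cdot v=2s^{-1}[R(\zeta)E\,\xi\cdot v]\qquad(v\in T_x\Sigma).$$

**Lemma 2.** For unit vectors $v\in T_x\Sigma$,
$$\omega=-[\operatorname{div}^\circ(QEz)]+O(s^2\Theta),\qquad s\,\omega_R\cdot v=-[\operatorname{div}^\circ(REv)]+O(s^2\Theta),\tag{6}$$
$$\nabla^\Sigma\theta_0=X^\top+\omega_Q+O(s\Theta),\qquad |\nabla^\Sigma D|\lesssim\sqrt{D\,J(2s)}+|\omega_{\zeta^8}|+s\Theta.\tag{7}$$
For $s\le s_*$, with $\mathcal S=E(\zeta^7ae+\zeta^6qz)$,
$$\operatorname{div}_\Sigma X\ge\dot J+J+\kappa D+s^{-2}[\operatorname{div}^\circ\mathcal S]-CsJ(2s)-Csk_*\Theta.\tag{8}$$

*Proof.* First compute in Euclidean space. Then
$$\dot\theta_0=D+[(2|\xi|^2-2)QE],\qquad s\,\partial_v[RE]=[(2\zeta R-R')E\,u\cdot v+2RE\,\xi\cdot v].$$
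These give (6) and (7). Next,
$$s^2\operatorname{div}_\Sigma X=[(-7\zeta^6q+2\zeta^8q+2\zeta^7\xi\cdot u)E],$$
$$s^2(\dot J+J)=[(-9+2\zeta^2+2|\xi|^2)\zeta^6qE].$$
Their difference is $[(2\zeta^7\xi\cdot u+(2-2|\xi|^2)\zeta^6q)E]$. This equals $[\operatorname{div}^\circ\mathcal S]$, because $\xi\cdot u=-a\,\xi\cdot e$.

In $M$, the derivatives of $z$ in $y$ and in $x$ are $\pm\mathrm{Id}+O(s^2|z|^2)$ in rescaled units. Radially parallel unit fields have first derivatives $O(s^2|z|)$ and second derivatives $O(s^2)$. This gives the errors in (6) and (7).

For (8), regard $\operatorname{Ric}$ as the unrescaled Ricci endomorphism. The standard expansion of a radially parallel field, together with $e\cdot\nabla e=0$, gives
$$\operatorname{div}_\Sigma e=-\tfrac12s^2\,z\cdot\operatorname{Ric}e+O(s^2|u||z|+s^3|z|^2).$$
The same formula, with $-z$ in place of $z$, holds for the divergence in $x$ of the transported vector $\nu$. Each of these two terms adds $\frac12[\zeta^7E\,z\cdot\operatorname{Ric}\nu]$ to
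$$\operatorname{div}_\Sigma X-\dot J-J-s^{-2}[\operatorname{div}^\circ\mathcal S].$$
All remaining corrections are
$$O\big([|u||\zeta|^5\tilde E]+s\Theta\big)=O\big(sJ(2s)+s\Theta\big).$$
Now write $z=\zeta\nu+\xi$. The normal part contributes at least $\kappa D$. The tangential part contributes $-\frac12[\operatorname{div}^\circ(\zeta^7E\operatorname{Ric}\nu)]+O(s\Theta)$, which is $O(sk_*\Theta)$ by (5). ∎

**Lemma 3.** We have $|\omega|\lesssim\min(1,sK)\Theta$ and $|\omega_R|\lesssim K\Theta$. Moreover,
$$|\omega_R|\lesssim s^{-1}\theta\,\min(1,sK)^{4/3}.\tag{9}$$

*Proof.* The first two bounds follow from (5), (6) and the trivial bound $|\omega|+s|\omega_R|\lesssim\Theta$. For (9) we may therefore assume $sK\le1$.

Expansion to first order in $u$ gives
$$2R(\zeta)E\,\xi\cdot v=\operatorname{div}_\Sigma\big(R'(h)(z\cdot v)Ee-R(h)Ev\big)+O(q\tilde E+s^2\hat E).$$
Indeed, for $a\ge0$ both sides equal
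$$2E\big(R(h)\,z\cdot v+R'(h)(z\cdot u)(z\cdot v)-hR(h)\,u\cdot v\big)$$
up to this error. With $W=[qQE]$ we obtain $s|\omega_R|\lesssim W(2s)+s^2\Theta$.

As in (6), at scale $t$ we have
$$\dot W=[q\zeta^8E]-[\operatorname{div}^\circ(qQEz)]+O(t^2\Theta).$$
By (5) and Hölder's inequality, the middle term is bounded by
$$Ct[k|u|\tilde E]\lesssim tk_*\Theta^{2/3}W(2t)^{1/3}.$$
Also $W(0+)=0$, and $\beta(2t)\gtrsim1/\theta(s)$ for $t\le s$. Therefore
$$W(s)\lesssim\theta(s)(sK)^2+\int_0^s tK\,\theta(t)^{2/3}W(2t)^{1/3}d^*t .$$
Inserting $W\lesssim\theta$ gives $W\lesssim\theta\,sK$ at all scales. Inserting this gives $W\lesssim\theta(sK)^{4/3}$. ∎

Define
$$Z=\int_0^\infty\beta\,\frac{|\omega_Q|^2+|\omega_{\zeta^8}|^2}{\Theta}\,d^*s,\qquad \Gamma^2=k_*^2+\gamma(G+LZ).$$
By Lemma 3, $Z$ is bounded on $\Sigma$. Note that $\gamma K^2\lesssim\Gamma^2$. By (2)–(4), (7) and Cauchy–Schwarz,
$$\int_0^\infty\theta^{\gamma-2}|\nabla^\Sigma\theta|^2d^*r\lesssim G+Z+1.\tag{10}$$

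## 4. Averaging the normal over scales

For $s\le s_*$, put $\varpi_s(t)=\min(1,s/t)^2$ and
$$B(x,s)=1+\gamma\int_0^\infty\beta D\,\varpi_s\,d^*t .$$
By Lemma 1(b), (c) and (4), $1\le B\lesssim\Lambda^2$.

**Lemma 4.** If $s\le s_*$ and $sK\le1/\delta$, then $\theta(s)^{\gamma-1}\Theta(2s)\lesssim B(s)$.

*Proof.* For $r\le s$, let $p(r)=\langle\varpi_s\theta_0\rangle(r)$. Then
$$p(0+)=3\pi,\qquad \Theta(r)\lesssim p(r)\lesssim p(s),\qquad \Theta(2s)\lesssim p(s)\le\theta(s).$$
Since $p(r)\ge(r/s)^{20}p(s)$, we also have
$$\theta(r)\le p(r)+(r/s)^{20}\theta(s)\le2p(r)\,\theta(s)/p(s).\tag{11}$$

As $\varpi_s$ is nonincreasing, $\dot p\le\langle\varpi_s(D+|\omega|)\rangle$. For $t\ge r$, Lemma 1(c) gives
$$\Theta(t)\lesssim(t/r)^2\Theta(r)+\int_r^t(t/\tau)^2D(2\tau)\,d^*\tau+\mathcal At^{10}.$$
Insert this in $|\omega|\lesssim\min(1,tK)\Theta$, and use $\mathcal Ar^{10}\le r$. The result is
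$$\dot p\le C\langle\varpi_sD\rangle+C\min(1,rK)\,p .$$
Multiply by $\gamma p^{\gamma-1}$ and integrate over $(0,s)$:
$$p(s)^\gamma\lesssim1+\gamma\int_0^sp^{\gamma-1}\langle\varpi_sD\rangle\,d^*r+\gamma L\,p(s)^\gamma .$$
By (1), the last term can be absorbed when $c_0$ is small. Multiply by $(p(s)/\theta(s))^{1-\gamma}\le1$ and use (11) and (3). This gives $p(s)\theta(s)^{\gamma-1}\lesssim B(s)$. ∎

Put $n(x)=e\otimes e$ and
$$\eta_s(x)=\frac{s\,\Gamma(x)}{\sqrt{B(x,s)}}.$$

**Lemma 5.** For $s\le s_*$ there is a $C^1$ field $N_s$ of symmetric endomorphisms of $TM$ along $\Sigma$ such that
$$|N_s-n|+s|\nabla^\Sigma N_s|\lesssim\eta_s .$$

*Proof.* Let $\mathbf D=[\zeta^8E\,\nu\otimes\nu]$, transported to $x$, and set
$$N=N_s=\frac1B\Big(n+\gamma\int_0^\infty\beta\,\mathbf D\,\varpi_s\,d^*t\Big).$$
This is an average of projections, so $|N|\le1$. At scale $t$,
$$|\mathbf D-Dn|\lesssim t\sqrt{DJ(2t)},\qquad |\nabla\mathbf D-n\nabla D|\lesssim\sqrt{DJ(2t)}+t\Theta .$$
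Since $t^2\varpi_s\le s^2$, Cauchy–Schwarz gives $B|N-n|\lesssim s\sqrt{\gamma BG}$. This proves the first bound.

Differentiating $N$ and using (7), we get
$$B|\nabla N|\lesssim k+\gamma\int_0^\infty\Big(|\nabla\beta|D+\beta\sqrt{DJ(2t)}+\beta t\Theta+\beta|\omega_{\zeta^8}|\Big)\varpi_s\,d^*t .$$
We claim that each term is $O(\sqrt B\,\Gamma)$. This is clear for $k$. The first term of the integral is at most
$$\gamma\int\theta^{\gamma-2}|\nabla\theta|\,\langle\varpi_sD\rangle\,d^*r\lesssim\sqrt{\gamma B(G+Z+1)},$$
by (10) and $\langle D\rangle\lesssim\theta$. The second is $O(\sqrt{\gamma BG})$, and the third is $O(\Lambda s_*+1)$.

For the fourth, (4) lets us restrict to $t\le s_*$. By (9), scales with $tK\notin[\delta,1/\delta]$ contribute
$$O(\Lambda\delta^{1/3}K)=O(\sqrt\gamma\,K).$$
The remaining scales have $d^*t$-measure at most $2L$. On them, Lemma 1(b) and Lemma 4 give
$$\gamma\beta\Theta\,\varpi_s(t)\lesssim\varpi_s(t)B(t)\le B(s),$$
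where we used $\varpi_s(t)\varpi_t(\tau)\le\varpi_s(\tau)$. By Cauchy–Schwarz, these scales contribute $O(\sqrt{\gamma LZB})$. ∎

Write $\|\mathcal Y\|=\sum_{i,j\le1}|\nabla^i\partial_\nu^j\mathcal Y|$. The next lemma lets us replace the curvature in (5) by $\eta_s$.

**Lemma 6.** At any scale $t\le s\le s_*$,
$$\big|[\operatorname{div}^\circ\mathcal Y]\big|\lesssim\Big[\eta_s(y)\sup_{|\nu'-\nu|\le C\eta_s(y)}\|\mathcal Y\|(y,\nu')\Big].$$

*Proof.* View $\mathcal Y$ as a function of $y$ and of the rank-one projection $\nu\otimes\nu$. Extend it to all symmetric endomorphisms, using the nearest-point retraction and an $O(3)$-invariant cutoff.

The tangential divergence of $y\mapsto\mathcal Y(y,N_s(y))$ integrates to zero. Hence $[\operatorname{div}^\circ\mathcal Y]$ is the integral of the tangential trace of
$$\nabla\mathcal Y(y,n)-\nabla\mathcal Y(y,N_s)-\partial\mathcal Y(y,N_s)\nabla N_s .$$
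Now apply Lemma 5. Where $\eta_s$ is small, use the mean value theorem. Elsewhere the supremum ranges over all $\nu'$, provided $C$ is large. ∎

## 5. Summing the errors

Let $\Phi(\eta)=\min(\eta,\eta^2,\eta^3/\delta^2)$. Put
$$\Psi(x,s)=s^{-2}[\Phi(\eta_s(y))\hat E]\quad\text{for }s\le s_*,$$
and $\Psi=0$ otherwise. For $i=1,2$, put
$$\mathcal R_i=\iint\ell^{\,i}\theta^{\gamma-1}\Psi\,d^*s\,d\mu .$$

**Lemma 7.** If $c_0$ is small, then
$$\mathcal R_1+\mathcal R_2+\int Z\,d\mu\lesssim L^3\Big(\mathcal E+\gamma\int G\,d\mu\Big).$$

*Proof. Step 1: $\ell$ is rarely large.* Suppose $\theta(x,\delta s)\ge\delta^3\theta(x,s)$. Splitting the integral defining $\beta$ at $\delta s$ gives
$$\ell(x,s)\le20L+\Lambda\delta^{17}\lesssim L.$$
At any other point $x$, the ball of radius $\delta s$ about $x$ has $\mu$-measure $O(\delta^5s^2\theta(x,s))$. By covering, such points occupy area $O(\delta^2s^2\theta)$ in each ball of radius $s$. Hence Lemma 1 gives
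$$\rho_i(y,s):=s^{-2}\int\ell^{\,i}\theta^{\gamma-1}(x,s)\,\hat E\,d\mu(x)\lesssim L^i\theta(y,s)^{\gamma-1}\Theta(y,2s)+\delta^2\Lambda^3 .$$
By Lemma 4, $\rho_i\lesssim L^iB$ when $sK(y)\le1/\delta$. For all $s\le s_*$ we have $\rho_i\lesssim\Lambda^3$.

*Step 2: the sum over scales.* By Fubini,
$$\mathcal R_i=\iint\rho_i\,s^{-2}\Phi(\eta_s)\,d^*s\,d\mu(y).$$
Fix $y$. Since $1\le B\lesssim\Lambda^2$, the scales with $sK\le1/\delta$ contribute at most
$$CL^i\int_0^\infty\min\big(\Lambda\Gamma/s,\ \Gamma^2,\ s\Gamma^3/\delta^2\big)\,d^*s\lesssim L^{i+1}\Gamma^2 .$$
On the other scales use $\Phi(\eta_s)\le s\Gamma$. They contribute $O(\Lambda^3\delta K\Gamma)=O(\Gamma^2)$. Thus
$$\mathcal R_i\lesssim L^{i+1}\int\Gamma^2d\mu.\tag{12}$$

*Step 3: the term $Z$.* Let $s\le s_*$ and $I=[\eta_s1_{\eta_s>\delta}\hat E]$. By (6) and Lemma 6,
$$s|\omega_R|\lesssim\min(\Theta,\ \delta\Theta+I).$$
If $I\ge\delta\Theta$, split $I$ at $\eta_s=1$ and apply Cauchy–Schwarz. This gives
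$$|\omega_R|^2/\Theta\lesssim s^{-2}\min(I,I^2/\Theta)\lesssim\Psi .$$
If $I<\delta\Theta$, then $|\omega_R|\lesssim s^{-1}\Theta\min(\delta,sK)$. Together with (9), this gives
$$\beta|\omega_R|^2/\Theta\lesssim\Lambda^2s^{-2}\min(\delta,sK)\min(1,sK)^{4/3}.$$
The integral of the right side over all scales is $O(\Lambda^2\delta^{1/3}K^2)=O(\Gamma^2)$. Hence
$$\int Z\lesssim\mathcal R_1+\int\Gamma^2\lesssim L^2\int\Gamma^2 .$$

By the definition of $\Gamma$, it follows that
$$\int\Gamma^2\lesssim\mathcal E+\gamma\int G+\gamma L^3\int\Gamma^2.$$
Absorb the last term using (1), and apply (12). ∎

## 6. The two main inequalities

Fix a small $\varepsilon>0$. The first inequality shows that differentiating the weight $\theta^{\gamma-1}$ costs almost nothing.

**Lemma 8.**
$$\iint\beta\,(\operatorname{div}_\Sigma X-\dot J)\,d^*s\,d\mu\le C\varepsilon\int G+C_\varepsilon\Big(\mathcal R_1+\int Z+\mathcal A\Big).$$

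*Proof.* Apply first variation to the $C^1$ field $\int_0^\infty\theta^{\gamma-1}\langle X\rangle\,d^*r$, and integrate the $\dot J$ term by parts in $r$. The boundary terms vanish. The left side becomes
$$(1-\gamma)\iint\theta^{\gamma-2}\Big(\nabla^\Sigma\theta\cdot\langle X\rangle-\dot\theta\,\langle J\rangle\Big)\,d^*r\,d\mu .$$
By (2), $|\langle X^\top\rangle|^2\lesssim\theta\langle J\rangle$. So (7) gives
$$\nabla^\Sigma\theta\cdot\langle X\rangle\le|\langle X^\top\rangle|^2+\varepsilon\theta\langle J\rangle+C_\varepsilon\theta\,\big\langle|\omega_Q|^2/\Theta+s^2\Theta\big\rangle .$$
In view of (3), it suffices to prove
$$|\langle X^\top\rangle|^2\le(\dot\theta+C\varepsilon\theta)\langle J\rangle+C_\varepsilon\theta\langle\Psi\rangle.\tag{13}$$

Fix $x$. Call a scale $t\le s_*/2$ *bad* if $|\omega(t)|\ge\varepsilon\Theta(t)$. For such $t$ and any $s\in[t,2t]$, (6) and Lemma 6 give $\varepsilon\Theta(t)\lesssim[\eta_s\hat E](t)$. The part where $\eta_s\le c\varepsilon$ can be absorbed, and elsewhere $\Phi(\eta_s)\gtrsim\varepsilon\eta_s$. Thus $\Theta(t)/t^2\lesssim_\varepsilon\Psi(s)$.

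Let $t(\tau)$ be the first bad scale $\ge\tau$, or $\infty$ if there is none. Put
$$\chi(\tau)=\min\big(1,\ \varepsilon\log(t(\tau)/\tau)\big).$$
Then $\chi$ vanishes at bad scales, and $\dot\chi\ge-\varepsilon$ as a distribution. By Lemma 1(a),
$$(1-\chi(\tau))\,\frac{\Theta(\tau)}{\tau^2}\lesssim_\varepsilon\int_\tau^{2e^{1/\varepsilon}\tau}\Psi\,d^*s.\tag{14}$$

Scales above $s_*/2$ contribute $O((r/s_*)^{20}\mathcal A^{3/2})\le\varepsilon\theta(r)$ to $\langle|\omega|\rangle(r)$. Hence $\langle\chi|\omega|\rangle\lesssim\varepsilon\theta$. Integrating by parts, and using $\dot\theta\ge20(\langle\theta_0\rangle-\theta_0)$, we get
$$\langle\chi D\rangle\le\langle\chi\dot\theta_0\rangle+C\varepsilon\theta\le\dot\theta+20(1-\chi)\theta_0+C\varepsilon\theta .$$
On the other hand, (2) and Cauchy–Schwarz give
$$|\langle X^\top\rangle|^2\le\big(\langle\chi D\rangle+C\varepsilon\theta\big)\langle J\rangle+C_\varepsilon\theta\,\langle(1-\chi)J\rangle .$$
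Since $J\lesssim\Theta/s^2$ and $\langle J\rangle\lesssim\theta/r^2$, (14) bounds both terms containing $1-\chi$ by $C_\varepsilon\theta\langle\Psi\rangle$. This proves (13). ∎

The second inequality handles the remaining term in (8).

**Lemma 9.**
$$\iint_{s\le s_*}\beta\,s^{-2}[\operatorname{div}^\circ\mathcal S]\,d^*s\,d\mu\ge-C\varepsilon\int G-C_\varepsilon(\mathcal R_2+\mathcal E).$$

*Proof.* Fix $x$ and $s\le s_*$. Put $\psi=h^6E$, which does not depend on $\nu$, and
$$\mathcal S'=E\big((\zeta^7a-h^7)(e-a\nu)+\zeta^6qz\big).$$
The difference $\mathcal S-\mathcal S'$ is $Eh^7e$ plus a multiple of $\nu$. Therefore $A:\partial\mathcal S'=A:\partial\mathcal S$ and $[\operatorname{div}^\circ\mathcal S']=[\operatorname{div}^\circ\mathcal S]$. Also $|\mathcal S'|\lesssim qw^6\tilde E$.

In Steps 1–3 we compute with $\nabla z=\mathrm{Id}$, $\nabla e=0$ and $\operatorname{div}A=0$. Step 4 accounts for the ambient curvature.

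*Step 1: two identities.* On a minimal surface, $\nabla a=Ae^\top$, $|\nabla a|^2=\tilde k^2q/2$ and $\Delta a=-\tilde k^2a$. Thus, for a function $F(q)$, and with $f=qF'$,
$$\Delta_\Sigma F(q)=\tilde k^2\big(2(1-q)f'-f\big).\tag{15}$$
Next, differentiation in $\nu$ gives
$$A:\partial\mathcal S=E\big(5\zeta^6aA(\xi,e^\top)+\zeta^7A(e^\top,e^\top)+6\zeta^5qA(\xi,\xi)\big).$$
Since $\nabla q=-2aAe^\top$ and $|\zeta^6-h^6|\lesssim|u||z|w^5$, it follows that
$$A:\partial\mathcal S=\tfrac54\nabla q\cdot\nabla\psi+O(\tilde kqw^5\tilde E).\tag{16}$$

*Step 2: small angles.* Let $\sigma(q)$ be a fixed smooth cutoff function of $q/\delta^2$, equal to $1$ for $q\le\delta^2$ and to $0$ for $q\ge2\delta^2$. Let $U=\{\delta^2\le q\le2\delta^2\}$, and let $F_1'=\sigma$. By (5), (16) and integration by parts,
$$[\operatorname{div}^\circ(\sigma\mathcal S')]\ge\tfrac54[\psi\Delta F_1]-C[\tilde k|u|w^61_U\tilde E]-CT,\qquad T=[\tilde kqw^51_{q\le2\delta^2}\tilde E].$$
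By (15), $\Delta F_1\ge-C\tilde k^21_U$. Also $w^6\lesssim|h\zeta|^3+|u||z|w^5$. Young's inequality then gives
$$[\operatorname{div}^\circ(\sigma\mathcal S')]\ge-C_1\varepsilon^{-1}[\tilde k^2\psi1_U]-\varepsilon[q\zeta^6\tilde E]-CT.\tag{17}$$
On $\{q\le2\delta^2\}$ we have $q\lesssim\delta^{2/3}q^{2/3}$. So Young's inequality with exponents $3$ and $3/2$ gives
$$T\lesssim\delta^{2/3}\big[(\min(\tilde k,\tilde k^3)+qw^6)\tilde E\big].\tag{18}$$

*Step 3: the curvature in $U$.* Choose a smooth nondecreasing $f_0$ that vanishes on $[0,\frac12]$, has slope $1$ on $[1,2]$, and is constant on $[3,\infty)$. Define $F_2$ by $F_2(0)=0$ and $qF_2'=\delta^2f_0(q/\delta^2)$.

By (15), $\Delta F_2\ge\tilde k^2(1_U-C\delta^2)$. Integrating by parts twice gives
$$[\tilde k^2\psi1_U]\le C\delta^2[\tilde k^2\psi]+[\operatorname{div}^\circ(F_2(q)\nabla\psi)],$$
where $\nabla\psi$ is the ambient gradient. Put
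$$\mathcal Z=(1-\sigma)\mathcal S'-C_1\varepsilon^{-1}F_2(q)\nabla\psi .$$
Combining the last inequality with (17), we obtain
$$[\operatorname{div}^\circ\mathcal S]\ge[\operatorname{div}^\circ\mathcal Z]-\varepsilon[q\zeta^6\tilde E]-CT-C_\varepsilon\delta^2[\tilde k^2\psi].\tag{19}$$

*Step 4: ambient curvature.* The Codazzi equation gives $\operatorname{div}A=O(s^2)$ in the rescaled metric. Combine this with the bounds on $z$ and $e$ from Lemma 2, and with $e\cdot\nabla e=0$ and $e\cdot\Delta e=-|\nabla e|^2$.

The formulas for $\Delta a$ and $|\nabla a|^2$ then acquire errors $O(s^2(|u|+\tilde k+s^2))$, up to powers of $1+|z|$. We have $|F_i'|+|F_i''|\lesssim\delta^{-2}$. So the total additional error in (19) is at most
$$C_\varepsilon\delta^{-2}s^2\big[|u|w^3\tilde E+(\tilde k+s^2)\hat E\big]\le C_\varepsilon\big(s[qw^6\tilde E]+\delta^{-4}s^3k_*\Theta\big).\tag{20}$$

*Step 5: large angles.* The field $\mathcal Z$ vanishes for $q\le\delta^2/2$. We have $|F_2^{(j)}|\lesssim q^{1-j}$ and $|\sigma^{(j)}|\lesssim q^{-j}$ for $j\le2$, and $s^2\le\delta$. Direct differentiation therefore gives
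$$\|\mathcal Z\|\lesssim_\varepsilon|u|w^4\tilde E .$$
Write $\eta=\eta_s(y)$. We claim that, for $\delta\le\lambda\le1$,
$$\eta\sup_{|\nu'-\nu|\le C\eta}\|\mathcal Z\|\lesssim_\varepsilon\big(\lambda qw^6+\lambda^{-1}\Phi(\eta)\big)\tilde E.\tag{21}$$
The left side vanishes unless $|u|+\eta\gtrsim\delta$. There are two cases.

- If $\eta\ge|u|$, then $\eta\gtrsim\delta$. The left side is $\lesssim_\varepsilon\min(\eta,\eta^2)\tilde E\lesssim\Phi(\eta)\tilde E$.
- If $\eta<|u|$, then $|u|\gtrsim\delta$. The left side is $\lesssim_\varepsilon(\eta|u|w^4+\eta^5)\tilde E$, and $\eta^5\le\Phi(\eta)$. We have $\eta|u|w^4\le\lambda qw^6$ unless $\lambda|u|w^2\le\eta$. In that event, $\eta|u|w^4\le\lambda^{-1}\eta^2w^2$ and $w^2\lesssim\min(|z|^2,\eta/\delta^2)$.

This proves (21). Apply Lemma 6 and (21) with $\lambda=\varepsilon/(C_\varepsilon\ell)$, which is at least $\delta$ because $\ell\le\Lambda$. Together with (18)–(20), this gives
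$$\begin{aligned}s^{-2}[\operatorname{div}^\circ\mathcal S]\ge{}&-C\varepsilon\Big(J(2s)+\ell^{-1}s^{-2}[qh^6\tilde E]\Big)-C_\varepsilon\ell\,\Psi\\&-C_\varepsilon\Big(\delta^2[k^2h^2\tilde E]+\delta^{2/3}s^{-2}[\min(\tilde k,\tilde k^3)\hat E]+\delta^{-4}sk_*\Theta\Big).\end{aligned}$$

*Step 6: integration.* Integrate against $\beta\,d^*s\,d\mu(x)$. Exchanging $x$ and $y$ preserves $q$ and exchanges $|h|$ with $|\zeta|$. By Lemma 1(a), we may replace $\theta(x,s)$ by $\theta(y,s)$ at the cost of enlarging $\tilde E$.

The two terms multiplied by $C\varepsilon$ therefore each integrate to $O(\int G)$. For the second one we use $\beta/\ell=\theta^{\gamma-1}\lesssim\beta$. The term $\ell\Psi$ integrates to $\mathcal R_2$.

The three terms in the second line are all $O(\mathcal E)$:

- The first integrates to $O(\delta^2\Lambda^3\mathcal E)$, by Lemma 1(c) centred at $y$.
- The second integrates to $O(\delta^{2/3}\Lambda^3\mathcal E)$, since $\rho_1\lesssim\Lambda^3$ and $\int_0^\infty s^{-2}\min(sk,s^3k^3)\,d^*s=2k^2$.
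- The third integrates to $O(\delta^{-4}\Lambda^2s_*\mathcal E)$. ∎

## 7. Proofs of the results

**Proof of Theorem A.** Integrate (8) against $\beta\,d^*s\,d\mu$. By (4) and Lemmas 7–9,
$$\int G+\kappa\iint\beta D\le C\varepsilon\int G+C_\varepsilon L^3\Big(\mathcal E+\gamma\int G\Big).$$
Choose $\varepsilon$ so that $C\varepsilon\le\frac14$. Then choose $c_0$ small enough for Lemmas 4 and 7, and so that $C_\varepsilon\gamma L^3\le\frac14$. Since $\int G$ is finite, we obtain
$$\int G+\iint\beta D\lesssim L^3\mathcal E .$$
Using (1), we conclude that
$$\int K^2d\mu\lesssim L^3\mathcal E,\qquad \int B(x,r_0)\,d\mu\lesssim\mathcal E.\tag{22}$$

We may assume $\mathcal E\le\mathcal A^{3/2}$, since otherwise the theorem is immediate. Cover $M$ by $O(r_0^{-3})$ balls of radius $r_0/2$ with bounded overlap. For suitable constants, each of the following holds outside a set of area $\mathcal A/10$.

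1. $r_0K(x)\le1$. This follows from (22) and Chebyshev's inequality.
2. $\Theta(x,2r_0)\gtrsim\mathcal Ar_0=\mathcal A^{1/2}$. To see this, discard the covering balls of $\mu$-measure less than $c\mathcal Ar_0^3$.
3. $\theta(x,r_0)\lesssim\Theta(x,2r_0)$. Indeed, $1/(r_0^2\Theta(x,2r_0))$ has $\mu$-integral $O(1)$ over each covering ball. Lemma 1(a) and Fubini then give $\int\theta(x,r_0)/\Theta(x,2r_0)\,d\mu\lesssim\mathcal A$.

Where all three hold, Lemma 4 gives
$$B(x,r_0)\gtrsim\mathcal A^{\gamma/2}=e^{L/2000}.$$
By (22), $\mathcal E\gtrsim\mathcal A\,e^{L/2000}$. This is Theorem A. ∎

**Proof of Theorem B.** The Gauss equation and Gauss–Bonnet give
$$\int_\Sigma|A|^2=2\int_\Sigma\sec_M(T\Sigma)-4\pi\chi(\Sigma),$$
so $\mathcal E\lesssim\mathcal A+b$. For large $\mathcal A$, Theorem A therefore gives
$$\mathcal A\exp\big(c(\log\mathcal A)^{1/4}\big)\lesssim b .$$
This proves the claim when $\mathcal A$ is large and $\mathcal A\ge\sqrt b$. In the other cases the claim is trivial.

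Caniato [Ca, Theorem 1.1] proved that every closed embedded minimal surface in a closed three-manifold satisfies
$$\dim H_1(\Sigma;\mathbb Z/2)\le C\big(\operatorname{Index}(\Sigma)+\operatorname{Area}(\Sigma)\big).$$
Hence $\mathcal E\lesssim\mathcal A+\operatorname{Index}(\Sigma)$, and the same argument gives the bound in terms of the index. ∎

**Proof of Corollary C.** By [BPS, Theorem 1.2], every closed orientable Riemannian surface of genus $g$ has $\lfloor\lambda g\rfloor$ homologically independent loops of length at most
$$C_\lambda\log(g+1)\sqrt{\operatorname{Area}/g}.$$
Part 1 follows from Theorem B, since the exponential factor absorbs the logarithm. The non-orientable form of this inequality in [MS, §4.1] gives the corresponding statement for non-orientable $\Sigma$.

For part 2, the coordinate functions show that a minimal surface in $S^3$ has $\lambda_1\le2$. If it is embedded, Theorem B gives $\lambda_1\cdot\operatorname{Area}=o(g)$. On the other hand, every large genus carries hyperbolic metrics with $\lambda_1$ bounded below by a positive absolute constant [Mi]. The supremum of $\lambda_1\cdot\operatorname{Area}$ in genus $g$ is therefore at least $cg$. ∎
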